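\documentclass{article}

\usepackage[english]{babel}
\usepackage[letterpaper,top=3cm,bottom=3cm,left=3.5cm,right=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\PSPACE}{\textup{PSPACE}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\title{Minimizing Completion Times of Stochastic Jobs\\ on Two Machines is PSPACE-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the non-preemptive scheduling of independent stochastic jobs on identical parallel machines, with the objective of minimizing the expected total completion time. Computing the optimal value was recently shown to be \#P-hard. The exact complexity remained open, and so did the hardness of computing an optimal policy. We prove that the problem is \PSPACE-complete for every fixed number $m\ge2$ of machines. This holds for unit weights and Bernoulli jobs, even if all numbers in the input are polynomially bounded in the number $N$ of jobs. Moreover, for every $\gamma>0$ it is \PSPACE-hard to approximate the optimal value within a factor $1+N^{-\gamma}$, so there is no FPTAS unless $\textup{P}=\PSPACE$. It is also \PSPACE-hard to compute the decisions of an optimal policy, or of any policy that comes within this factor.
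\end{abstract}

\section{Introduction}

This paper determines the computational complexity of one of the basic problems of stochastic scheduling, the minimization of the expected total completion time on identical parallel machines. The problem is easy if processing times are deterministic~\cite{BCS74}. It is also easy on a single machine, where it is optimal to take the Shortest Expected Processing Time first (SEPT)~\cite{Rot66}. We show that randomness and a second machine together make it \PSPACE-complete.

In the model we consider, $N$ jobs have to be processed without preemption on $m$ identical machines. The processing times $X_j\ge0$ are independent random variables with known distributions. A scheduling policy decides over time which jobs to start, based on what it has observed so far. Writing $S_j$ and $C_j=S_j+X_j$ for the start and completion time of job $j$, the goal is to minimize
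\[
\E\Bigl[\sum\nolimits_j C_j\Bigr].
\]
Our lower bounds use only \emph{Bernoulli jobs}. Such a job has an integer \emph{size} $p_j\ge1$ and a rational probability $q_j\in(0,1]$. With probability $q_j$ it is \emph{long}, meaning $X_j=p_j$, and otherwise it is \emph{zero}, meaning $X_j=0$. We call a family of instances \emph{polynomially bounded} if all sizes and the denominators of all probabilities are at most a fixed polynomial in $N$.

SEPT remains optimal on parallel machines when the distributions are stochastically comparable~\cite{WVW86}. Beyond such special cases, research has focused on approximation. The known guarantees for general distributions depend on the coefficients of variation~\cite{MSU99}, or on $m$ and $N$~\cite{IMP15}. For Bernoulli jobs there is an $\tilde O(\sqrt m)$-approximation~\cite{GMZ23}, and a PTAS if the number of distinct sizes is constant~\cite{AHSU25}. Most recently, Hwang~\cite{Hwang26} obtained a $(1+\eta)$-approximation for arbitrary Bernoulli jobs in time $2^{O(\eta^{-2}\log^2(N/\eta))}$ times a polynomial in the input length.

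Lower bounds are much more recent. Moseley, Pruhs, Uetz and Zhou~\cite{MPUZ26} proved that it is \#P-hard to decide whether the optimal value is at most a given threshold, for two-point distributions and a growing number of machines. Hwang~\cite{Hwang26} extended this to Bernoulli jobs on two machines. These results leave a gap between \#P and \PSPACE. They also concern only the optimal \emph{value}. On the instances used in both proofs SEPT is optimal, so an optimal \emph{policy} is trivial to find, and the hardness of finding one is posed as an open problem in~\cite{MPUZ26}. We are thus left with the following question.
\begin{quote}
\emph{What is the exact complexity of the problem, and is it hard to schedule optimally, or only to say what an optimal schedule costs?}
\end{quote}

\subsection{Our Results}

Our main result is that deciding whether some policy has expected total completion time at most a given threshold is \PSPACE-complete, already for polynomially bounded Bernoulli instances on two machines (Theorem~\ref{thm:two}). The reduction is many-one and creates an inverse polynomial gap. We then extend the result to every fixed $m\ge2$, using Turing reductions for $m\ge3$, and show that approximating the optimal value within a factor $1+N^{-\gamma}$ is \PSPACE-hard for every $\gamma>0$ (Theorem~\ref{thm:fixed}). There is little room for a larger factor. In view of~\cite{Hwang26}, hardness for Bernoulli jobs and a factor $1+1/\mathrm{polylog}\,N$ would give quasi-polynomial time algorithms for all of \PSPACE.

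We also answer the open question of~\cite{MPUZ26}. Unless $\textup{P}=\PSPACE$, no polynomial time algorithm can make the decisions of an optimal or $(1+N^{-\gamma})$-approximate policy. Unless $\PSPACE=\textup{MA}$, such policies cannot even be described by circuits of polynomial size (Theorem~\ref{thm:policy}).

The proof starts from the observation that, if all jobs have the same mean, then the objective depends on the policy only through the squared difference of the final machine loads. Slightly unequal means let us prescribe an order for some of the jobs. Under this order, the load difference follows a walk in which some steps are random and others are chosen by the policy. With polynomially bounded numbers, the position of the walk holds only $O(\log N)$ bits, which is too little to evaluate a formula. The memory comes instead from \emph{probes}. A probe is a job that is almost always zero and otherwise very long. It can be started at any time at almost no cost, except for a penalty that is quadratic in the distance between the walk and a target specific to the probe. Each clause of a quantified formula gets a probe, and the walk hits its target when a literal of the clause is true. The set of unstarted probes then records which clauses are still unsatisfied.

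\subsection{Scheduling Policies and Idle Time}

We use the standard notion of a non-anticipatory policy~\cite{MRW84}, with the same convention for zero processing times as in~\cite{MPUZ26,AHSU25,Hwang26}. A zero job completes at the instant it starts, and its machine can be reused at that instant. The outcome of a Bernoulli job is therefore known as soon as the job is started. A randomized policy is a mixture of deterministic ones, so we consider only deterministic policies.

The \emph{load} of a machine is the total processing time of the jobs started on it so far. A policy for Bernoulli jobs is \emph{non-idling} if it repeatedly picks a job, as a function of the outcomes seen so far, and starts it on a machine of least load as soon as that machine is free. Policies may leave machines idle, but for Bernoulli jobs this does not help; see~\cite{AHSU25,Hwang26}.

\begin{fact}\label{fact:nonidle}
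For Bernoulli jobs and any policy $\Pi$, there is a non-idling policy that takes the jobs in the same order as $\Pi$. In every realization, it starts each job no later than $\Pi$ does.
\end{fact}

The upper bound that matches our hardness results is routine, and holds well beyond Bernoulli jobs. Both facts are proved in Appendix~\ref{app:proofs}.

\begin{fact}\label{fact:pspace}
Suppose that $m$ is part of the input and that all distributions have finite support and are given explicitly by rational numbers. Then deciding whether some policy has $\E[\sum_jC_j]$ at most a given threshold is in \PSPACE.
\end{fact}

Since $\sum_j\E[X_j]$ does not depend on the policy, we work with start times. We write $\cost(\Pi)=\E[\sum_jS_j]$, and $\OPT_m(I)$ for the minimum cost of instance $I$ on $m$ machines. We return to completion times when we discuss approximation factors.

\subsection{Relation to Existing Lower Bounds}

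The closest results are the \#P-hardness theorems of~\cite{MPUZ26,Hwang26} described above. Both reduce from counting knapsack solutions. They therefore need exponentially large numbers, and they do not exclude an FPTAS. Their instances are designed so that the optimal policy has nothing to decide, whereas ours make it play a game of polynomially many rounds. We take from~\cite{MPUZ26} the idea of a job that blocks a machine with small probability. We use it in Lemma~\ref{lem:blocker} in much the same way as they do, and in a different role for the probes.

\PSPACE-hardness is known for stochastic problems with more combinatorial structure. Examples are scheduling with a form of precedence constraints and makespan objective~\cite{Pap85}, and adaptive stochastic packing in two or more dimensions~\cite{DGV05}. Condon, Feigenbaum, Lund and Shor~\cite{CFLS97} used interactive proofs to show that several stochastic problems are \PSPACE-hard to approximate, and we follow them in starting from a gap version of stochastic satisfiability. The quadratic identity for machine loads that we use in Section~\ref{sec:simulation} is classical. It underlies the bounds of Eastman, Even and Isaacs~\cite{EEI64} and, for stochastic jobs, the relaxations of M\"ohring, Schulz and Uetz~\cite{MSU99}.

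\subsection{Paper Organization}

Section~\ref{sec:game} introduces a combinatorial game and reduces stochastic satisfiability to it. Section~\ref{sec:two} shows that scheduling on two machines simulates this game, which gives the main theorem. Section~\ref{sec:more} derives the results for more machines, for approximation, and for computing policies.

\section{Hardness of a Slot Game}\label{sec:game}

Our reductions start from the following problem. We write the truth values as $+1$ (true) and $-1$ (false).

\begin{definition}[Stochastic formula]
A stochastic formula $\Psi$ consists of a CNF formula with $c\ge1$ clauses over variables $x_1,\dots,x_n$, each of which is either \emph{existential} or \emph{random}. The variables are set in this order. A player sets each existential variable, knowing all earlier values, and each random variable is set by a fair coin. The value $\val(\Psi)$ is the maximum probability with which the player can satisfy the formula.
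\end{definition}

Every language in \PSPACE\ has an interactive proof with public coins, perfect completeness, and soundness error at most $1/2$~\cite{Sha92}; see also~\cite[Chapter~8]{AB09}. Let the bits sent by the prover be existential variables and the coins be random variables. Express the verifier's final decision in CNF, using additional existential variables at the end. This gives the following well-known statement.

\begin{fact}\label{fact:ssat}
For every language in \PSPACE\ there is a polynomial time map from words to stochastic formulas $\Psi$, such that $\val(\Psi)=1$ for words in the language and $\val(\Psi)\le1/2$ for all other words.
\end{fact}

We next define the game. It describes two machines whose loads are staggered by half the length of a short job.

\begin{definition}[Slot game]
There are two machines, $0$ and $1$, and slots $0,1,2,\dots$, where slot $s$ belongs to machine $s\bmod2$. The machines have integer \emph{offsets} $y_0,y_1$, which start at $y_0=0$ and at a given value $y_1=z_*$. Each job $j$ has an integer \emph{width} $k_j\ge1$ and an integer \emph{offset} $z_j$. Some jobs of width $1$ or $2$ form the \emph{ladder}, which is partitioned into \emph{stages} $1,\dots,r$. The other jobs include $k+1$ \emph{fillers} of width $1$ and offset $0$, where $k$ is the largest width.

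In each step the player chooses an unplaced job $j$ and \emph{places} it at the first free slot $s_j$. With probability $1/k_j$, independently of all other jobs, it is long. It then occupies the slots $s_j,s_j+2,\dots,s_j+2(k_j-1)$, and $z_j$ is added to the offset of their machine. Otherwise it is zero and nothing changes.

When all jobs are placed, let $O_t$ be the set of slots occupied by the jobs of stages $1,\dots,t$. For a given weight $w\in(0,1]$, the player pays
\[
G=\frac{(y_0-y_1)^2}{4}+w\sum_{t=1}^rU_t,\qquad\text{where}\quad U_t=\sum_{s\in O_t}s-\binom{|O_t|}{2}.
\]
\end{definition}

Note that $U_t$ is a nonnegative integer, and that $U_t=0$ if and only if $O_t$ is an initial segment of the slots. This section proves the following theorem.

\begin{theorem}\label{thm:game}
Given a stochastic formula $\Psi$, one can compute in polynomial time a slot game with at least $n+c$ jobs and an integer $F\ge0$ with the following properties. The number of jobs, all widths and offsets, and the integer $1/w$ are bounded by a polynomial in $n+c$. The largest width satisfies $k\ge F+9cn$.
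\begin{enumerate}
\item[(a)] If $\val(\Psi)=1$, then some strategy that places the fillers last has $k\,\E[G]\le F+3cn$.
\item[(b)] If some strategy has $k\,\E[G]<F+9cn$, then $\val(\Psi)>1/2$. If in addition $x_1$ is existential, then the first job this strategy places has nonzero offset, and $\Psi$ still has value greater than $1/2$ when $x_1$ is fixed to the sign of that offset.
\end{enumerate}
\end{theorem}

\subsection{The Construction}

Let $A=20cn$ and $B=6nA$. For $0\le i\le n$, let $u_i$ be the number of random variables among $x_{i+1},\dots,x_n$. The initial offset of machine $1$ is $z_*=-2u_0$.

\medskip\noindent
\textbf{Defining the Gadgets:} A \emph{unit job} is a ladder job of width $1$. The ladder is a concatenation of three kinds of gadgets.
\begin{itemize}
\item \textsc{Choice}$(a)$ is a single stage of two unit jobs, with offsets $a$ and $-a$.
\item \textsc{Visit}$(L)$ has four stages of one unit job each, with offsets $L,0,-L,0$. Its \emph{midpoint} is the period between placing the second and the third of these jobs.
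\item \textsc{Toss} has two stages. The first is a unit job with offset $0$. The second consists of a \emph{coin}, which is a job of width $2$ and offset $4$, and a unit job with offset $0$.
\end{itemize}

\noindent
\textbf{Defining the Ladder:} The ladder consists of blocks $1,\dots,n$, in this order. Block $i$ consists of the following gadgets.
\begin{enumerate}
\item \textsc{Toss}, if $x_i$ is random.
\item \textsc{Choice}$(A+1)$ if $x_i$ is random, and \textsc{Choice}$(A)$ if $x_i$ is existential.
\item \textsc{Visit}$(\kappa B-\varepsilon A)$, for each clause $\kappa\in\{1,\dots,c\}$ and each $\varepsilon\in\{\pm1\}$ such that $x_i=\varepsilon$ satisfies clause $\kappa$.
\item \textsc{Choice}$(A)$.
\item \textsc{Visit}$((c+i)B)$.
\end{enumerate}

\noindent
\textbf{Defining the Probes:} A \emph{probe} with \emph{target} $\theta$ is a job outside the ladder with width $k$ and offset $-2\theta$. Clause $\kappa$ gets one probe with target $\kappa B$. Its \emph{own} visits are those created for $\kappa$ in step~3 of any block. Variable $x_i$ gets $A$ probes with target $(c+i)B$. Their own visit is the one in step~5 of block $i$. The only other jobs are the fillers.

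\medskip\noindent
\textbf{Choosing the Parameters:} Let $\lambda$ be the number of ladder jobs, let $b=c+nA$ be the number of probes, and let $Y=1+|z_*|+\sum_j|z_j|$. None of these depends on $k$. Set
\[
F=A\sum_{i=1}^nu_i,\qquad w=\frac1{12\,b\lambda^3},\qquad k=\frac{8\,b\,Y^2(F+A)}{w}.
\]
All these numbers are polynomially bounded. We will use that $k$ is at least each of $2b$, $2\lambda$, $b^2Y^2$, $b(F+A)$, $Y^2/w$ and $8(F+A)/w$.

\subsection{The Analysis}

Fix a strategy. For a random variable $x_i$, let $\eta_i=+1$ if the coin of block $i$ is long, and $\eta_i=-1$ otherwise. Let $\Omega_0$ be the event that no probe is long, and let $\Omega_j$ be the event that $j$ is the only long probe. These events are independent of the coins. The play on $\Omega_0$ is a function of the coin outcomes, and we call it the \emph{quiet play}.

At any moment of the quiet play, define the \emph{reading} of machine $a\in\{0,1\}$ as
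\[
\rho_a=y_a-\sum_{i:\ \text{coin $i$ is already placed}}\eta_i .
\]
Suppose the quiet play places probe $j$, with target $\theta$, on machine $a$. The \emph{charge} of $j$ is
\[
\chi_j=(\rho_a-\theta)^2+(\text{number of unplaced coins}),
\]
evaluated at that moment. The next lemma shows that the charge is what the player pays if the probe is long.

\begin{lemma}\label{lem:probe}
For every probe $j$ we have $\E[G\mid\Omega_j]\ge\E[\chi_j]$. If on $\Omega_j$ the strategy never places a ladder job on the machine of $j$ after $j$, then $\E[(y_0-y_1)^2/4\mid\Omega_j]=\E[\chi_j]$.
\end{lemma}

\begin{proof}
Fix the coin outcomes. Up to the placement of $j$, the play on $\Omega_j$ is the quiet play. Let $a$ be the machine of $j$, and let $y$ and $\rho$ be its offset and reading just before $j$ is placed. The offsets of the unit jobs sum to zero. So $z_*$ and the offsets of the long ladder jobs sum to $Z=2\sum_i\eta_i$. Put
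\[
R=y-\theta-Z/2=\rho-\theta-\sum_{i:\ \text{coin $i$ is unplaced}}\eta_i ,
\]
and note that $|R|\le Y$. Given the quiet play up to this moment, the unplaced coins are independent fair signs. Hence $\E[R^2]=\E[\chi_j]$.

If no long ladder job is placed on machine $a$ after $j$, then the final offsets are $y-2\theta$ and $Z-y$, and so $(y_0-y_1)^2/4=R^2$. Otherwise some ladder job occupies a slot $s\ge2k$. Since $|O_r|\le2\lambda\le k$, this gives $U_r\ge k$, and so $G\ge wk\ge Y^2\ge R^2$.
\end{proof}

Call the quiet play \emph{orderly} if, ignoring the probes, it places the ladder stage by stage, places each coin first within its stage, and places no filler before the ladder is complete.

In an orderly play, the occupied slots form an initial segment at the end of each stage, so all $U_t$ are zero. Every gadget occupies an even number of slots, and so every gadget begins on machine $0$. A \textsc{Toss} in block $i$ puts its coin on machine $1$ and changes $\rho_0$ by $-\eta_i$. A \textsc{Choice}$(a)$ changes $\rho_0$ by $a$ or $-a$, depending on which of its jobs goes first. Let $\sigma_i$ and $\sigma_i'$ be the signs of these changes in steps~2 and~4 of block $i$. A \textsc{Visit}$(L)$ has no net effect. At its midpoint, however, the first free slot belongs to machine $0$, and $\rho_0$ is raised by $L$.

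\begin{lemma}\label{lem:disorder}
If the quiet play fails to be orderly with probability $\pi_0$, then $\E[\sum_tU_t\mid\Omega_0]\ge\pi_0/4$.
\end{lemma}

\begin{proof}
Condition on the play up to the first decision that violates the order. There are two cases.

In the first case, the player places a filler or a job from a stage after $t$ while some job of stage $t$ is unplaced. With probability at least $1/4$, both of these jobs are long. Then $O_t$ misses the first slot of the former and contains a larger slot of the latter, so $U_t\ge1$.

In the second case, the earlier stages fill the slots $0,\dots,s-1$, and the player begins stage $t$ with the unit job instead of the coin. With probability $1/2$ the coin is long. It then occupies a slot that is at least $s+3$, while $|O_t|=s+3$. Again $U_t\ge1$.
\end{proof}

\begin{lemma}\label{lem:charge}
In an orderly quiet play, $\sum_j\chi_j\ge F$. If $\sum_j\chi_j<F+A$, then every probe is placed at the midpoint of one of its own visits, $\sigma_i=\eta_i$ for every random variable $x_i$, and the assignment $\sigma$ satisfies all clauses.
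\end{lemma}

\begin{proof}
Apart from the visits, the total contribution to either reading is at most $2n+4n+n+n(2A+1)\le4nA$ in absolute value. The four terms account for $z_*$, the offsets of the coins, the signs $\eta_i$, and the choices. So a probe placed at the midpoint of \textsc{Visit}$(L)$ sees a reading within $4nA$ of $L$, and a probe placed at any other time sees a reading within $4nA$ of $0$. Hence a probe that is not placed at the midpoint of one of its own visits misses its target by at least $B-A-4nA\ge nA$. Its charge is then at least $n^2A^2\ge n+A$.

Let $e_i$ be the value of $\rho_0$ at the end of block $i$, and let $e_0=0$. A probe of $x_i$ that is placed at its own visit has charge $e_i^2+u_i$. So every probe of $x_i$ has charge at least $u_i$, which proves $\sum_j\chi_j\ge F$.

Now assume $\sum_j\chi_j<F+A$. Then no probe is misplaced. As $x_i$ has $A$ probes and $e_i$ is an integer, we get $e_i=0$ for all $i$. For a random variable $x_i$, this means
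\[
-\eta_i+\sigma_i(A+1)+\sigma_i'A=0,
\]
which forces $\sigma_i'=-\sigma_i$ and $\sigma_i=\eta_i$. For both kinds of variables it follows that $\rho_0=\sigma_iA$ after step~2 of block $i$. The probe of clause $\kappa$ is placed at \textsc{Visit}$(\kappa B-\varepsilon A)$ in some block $i$, where it misses its target by $(\sigma_i-\varepsilon)A$. Its charge is less than $A$, so $\sigma_i=\varepsilon$, and $\sigma$ satisfies clause $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
(a) As long as all probes are zero, the player plays in an orderly way. It takes $\sigma_i=\eta_i$ for the random variables, follows a winning strategy for $\Psi$ on the existential variables, and takes $\sigma_i'=-\sigma_i$. It places the probes of $x_i$ at their own visit. It places the probe of a clause at the first of its own visits with $\sigma_i=\varepsilon$, which exists because $\sigma$ satisfies every clause. If a probe is long, the player next places all remaining ladder jobs, and then all remaining probes. In every case the fillers come last.

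In the quiet play each probe hits its target exactly, so $\sum_j\chi_j\le F+cn$. At the end $\rho_0=0$. Since $y_0+y_1=2\sum_i\eta_i$, this means $y_0=y_1$, so $G=0$ on $\Omega_0$.

Suppose some probe is long. The first such probe is placed at a slot $s\le2\lambda$ and occupies its machine up to slot $s+2k-2$. The remaining ladder jobs need at most $2\lambda\le k$ slots, so they are all placed on the other machine. All ladder slots are then smaller than $6\lambda$, and $w\sum_tU_t\le w\cdot\lambda\cdot2\lambda\cdot6\lambda=1/b$. Some probe is long with probability at most $b/k$. Two or more are long with probability at most $b^2/k^2$, and $(y_0-y_1)^2/4\le Y^2$ always holds. By Lemma~\ref{lem:probe} and $\Pr[\Omega_j]\le1/k$,
\[
k\,\E[G]\le\sum_j\E[\chi_j]+\frac{b^2Y^2}{k}+1\le F+cn+2\le F+3cn .
\]

(b) Consider any strategy. Let $\pi_0$ be the probability that the quiet play is not orderly. Let $\pi$ be the probability that it is \emph{good}, meaning that it is orderly and $\sum_j\chi_j<F+A$. We have $\Pr[\Omega_0]\ge1-b/k\ge1/2$ and $k\Pr[\Omega_j]\ge1-b/k$. Lemmas~\ref{lem:probe}, \ref{lem:disorder} and~\ref{lem:charge} give
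\begin{align*}
k\,\E[G]&\ge\frac{kw}{8}\,\pi_0+\Bigl(1-\frac bk\Bigr)\bigl((F+A)(1-\pi_0)-A\pi\bigr)\\
&\ge\Bigl(1-\frac bk\Bigr)(F+A-A\pi)\ \ge\ F+A(1-\pi)-1 .
\end{align*}
For $\pi\le1/2$ the last expression is at least $F+9cn$. So the assumption of (b) implies $\pi>1/2$.

Now play $\Psi$ by simulating the quiet play, with the random variables supplying the signs $\eta_i$. Set each existential variable $x_i$ to $\sigma_i$ as long as the play is orderly, and arbitrarily afterwards. This is a valid strategy, because an orderly play fixes $\sigma_i$ before it places the coin of any later block. By Lemma~\ref{lem:charge}, it satisfies the formula whenever the play is good. Hence $\val(\Psi)\ge\pi>1/2$.

Finally, the first job placed is the same in all plays, and in a good play it is neither a probe nor a filler. If $x_1$ is existential, this job belongs to the first \textsc{Choice}, and the sign of its offset is $\sigma_1$.
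\end{proof}

\section{Hardness of Scheduling on Two Machines}\label{sec:two}

We now turn the slot game into a scheduling instance and prove the main theorem.

\begin{theorem}\label{thm:two}
For every language in \PSPACE\ there is a polynomial time map from words to polynomially bounded Bernoulli instances $I^+$, together with rationals $K$ and $\delta\ge N^{-O(1)}$, such that
\[
\OPT_2(I^+)\le K\ \text{ for words in the language,}\qquad\OPT_2(I^+)\ge K+4\delta\ \text{ otherwise.}
\]
In particular, it is \PSPACE-complete under many-one reductions to decide whether some policy on two machines has $\E[\sum_jC_j]$ at most a given threshold.
\end{theorem}

There are two steps. We first show that two extra jobs add to the objective a reward for unequal final loads. We then use this reward to make the machines stay staggered, as they are in the slot game.

\subsection{Rewarding Unequal Loads}

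Let $I$ be a Bernoulli instance on two machines with total size $T=\sum_jp_j$, and let $q\in[1/2,1)$. For a non-idling policy and a realization, let $\Lambda=\sum_{j\in I}X_j$, let $\ell$ be the smaller final load, and let $\Gamma=\Lambda-2\ell$ be the difference of the final loads. Define
\[
\cost_q(\Pi)=\E\Bigl[\sum_{j\in I}S_j+\Lambda-(1-q)\Gamma\Bigr].
\]
Let $I^+$ consist of $I$ and two \emph{closing jobs} of size $3T$. The first, $J_1$, has probability $q$, and the second, $J_2$, has probability $1$. For a non-idling policy $\Pi$ for $I^+$ and $\omega\in\{\text{long},\text{zero}\}$, let $\Pi^\omega$ be the non-idling policy for $I$ that takes the jobs in the order that $\Pi$ uses when $J_1$ has outcome $\omega$.

\begin{lemma}\label{lem:closing}
$\OPT_2(I^+)$ is the minimum of $\cost_q$ over the non-idling policies for $I$. Moreover, every non-idling policy $\Pi$ for $I^+$ satisfies
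\begin{equation}\label{eq:closing}
\cost(\Pi)\ge q\,\cost_q(\Pi^{\mathrm{long}})+(1-q)\,\cost_q(\Pi^{\mathrm{zero}}).
\end{equation}
\end{lemma}

\begin{proof}
If $J_1$ and then $J_2$ are appended to a schedule for $I$, their expected start times are $\ell$ and $\ell+q\Gamma$. These sum to $\Lambda-(1-q)\Gamma$. So it suffices to prove~\eqref{eq:closing}.

Fix the outcomes of the jobs of $I$. Let $\tau$ be the time at which $\Pi$ starts its first closing job. Neither $\tau$ nor $\Lambda$ depends on the outcome $\omega$ of $J_1$. Given $\omega$, let $S_j$ refer to $\Pi$, let $S_j^\circ$, $\ell$ and $\Gamma$ refer to $\Pi^\omega$, and put
\[
\Delta_\omega=\sum_{j\in I^+}S_j-\Bigl(\sum_{j\in I}S_j^\circ+\Lambda-(1-q)\Gamma\Bigr).
\]
We show that $\Delta_{\mathrm{long}}\ge(1-q)(\Lambda-2\tau)$ and $\Delta_{\mathrm{zero}}\ge-q(\Lambda-2\tau)$. Then $q\Delta_{\mathrm{long}}+(1-q)\Delta_{\mathrm{zero}}\ge0$, and taking expectations gives~\eqref{eq:closing}. Note that $\ell\ge\tau$ and $\Lambda-2\tau=2(\ell-\tau)+\Gamma$. Also, $S_j\ge S_j^\circ$ for all $j\in I$, since the closing jobs can only delay other jobs.

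Let $\tau'$ be the start time of the first \emph{long} closing job. We claim that
\begin{equation}\label{eq:delay}
\sum_{j\in I}(S_j-S_j^\circ)\ge\ell-\tau'.
\end{equation}
The two schedules agree until that job is started. If no job of $I$ follows it, then $\ell=\tau'$ and we are done. Otherwise let $j$ be the last job of $I$, and let $V=\Lambda-X_j$. The machine of the closing job has received work $\tau'$ from $I$ and is then blocked for time $3T$, so $S_j\ge V-\tau'$. Under $\Pi^\omega$, the machine that does not receive $j$ has final load $V-S_j^\circ$, and this is at least $\ell$. Hence $S_j-S_j^\circ\ge\ell-\tau'$, which proves~\eqref{eq:delay}.

Let $\omega=\text{long}$, so that $\tau'=\tau$. If some job of $I$ follows both closing jobs, then it starts at time at least $3T$, and $\Delta_{\mathrm{long}}\ge(3T-T)-\Lambda\ge T\ge(1-q)(\Lambda-2\tau)$. Otherwise the closing jobs start at times $\tau$ and $\Lambda-\tau$. By~\eqref{eq:delay} and $1-q\le1/2$,
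\[
\Delta_{\mathrm{long}}\ge(\ell-\tau)+(1-q)\Gamma\ge(1-q)(\Lambda-2\tau).
\]

Let $\omega=\text{zero}$. Then $J_2$ starts at time $\tau'$, and $J_1$ starts no earlier than $\tau$. By~\eqref{eq:delay} and $q\ge1/2$,
\[
\Delta_{\mathrm{zero}}\ge\ell+\tau-(2\ell+q\Gamma)=-(\ell-\tau)-q\Gamma\ge-q(\Lambda-2\tau).\qedhere
\]
\end{proof}

\subsection{Simulating the Slot Game}\label{sec:simulation}

Take the slot game of Theorem~\ref{thm:game}. Let $M$ be its number of jobs, and recall that $Y=1+|z_*|+\sum_j|z_j|$. For a ladder job $j$ of stage $t$ let $r_j=r-t+1$, and for all other jobs let $r_j=0$. Set
\[
h=20M^4Y^3k^3,\qquad\nu=2h-Y,\qquad q=1-\frac h{2\nu}\in[1/2,3/4].
\]
The number $h$ will be the time between consecutive slots, and $\nu$ the approximate common mean of the jobs.

\medskip\noindent
\textbf{Defining the Instance $I$:} There are two deterministic \emph{starters}, of sizes $h/2$ and $3h/2+z_*$. For each job $j$ of the game there is a Bernoulli job with
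\[
p_j=2hk_j+z_j\qquad\text{and}\qquad q_j=\frac{\nu-wr_j/h}{p_j}.
\]
So $\E[X_j]=\nu-wr_j/h$. From $|z_j|<Y$ and $wr_j\le h$ we get
\begin{equation}\label{eq:prob}
\frac1{k_j}\Bigl(1-\frac{2Y}h\Bigr)\le q_j<\frac1{k_j}.
\end{equation}
The instances $I$ and $I^+$ are polynomially bounded.

\begin{lemma}\label{lem:simulation}
One can compute in polynomial time a number $K_1$ such that the following holds.
\begin{enumerate}
\item[(a)] For every strategy that places the fillers last, there is a non-idling policy $\Pi$ for $I$ with $\nu\,\cost_q(\Pi)\le K_1+\E[G]+1/k$.
\item[(b)] Let $\Pi$ be a non-idling policy for $I$ with $\nu\,\cost_q(\Pi)<K_1+1$. Then $\Pi$ begins with the two starters, and the order in which it takes the other jobs is a strategy with $\E[G]\le\nu\,\cost_q(\Pi)-K_1+1/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{An exact formula for the cost.} On a machine without idle time, the sum of $X_jS_j+X_j^2/2$ over its jobs is half the square of its final load. Summing over both machines gives
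\[
\sum_jX_jS_j=\frac{\Lambda^2+\Gamma^2}4-\frac12\sum_jX_j^2 .
\]
The start time $S_j$ is independent of $X_j$, and $\nu(1-q)=h/2$. So every non-idling policy for $I$ satisfies
\begin{equation}\label{eq:identity}
\nu\,\cost_q(\Pi)=K_0+\frac{\E[(\Gamma-h)^2]}4+\sum_{j\in I}(\nu-\E[X_j])\,\E[S_j],
\end{equation}
where $K_0=(\E[\Lambda^2]-h^2)/4-\sum_j\E[X_j^2]/2+\nu\,\E[\Lambda]$ does not depend on the policy. All terms after $K_0$ are nonnegative.

\emph{The constant $K_1$.} In the game, a unit job $j$ occupies the slot $s_j$. A coin $j$ occupies slots with sum $2s_j+2$ with probability $1/2$, and no slots otherwise. Let $d_t$ be the number of coins in stages $1,\dots,t$. Then every strategy satisfies
\begin{equation}\label{eq:slots}
\E\Bigl[\sum_jr_js_j\Bigr]=\sum_t\E[U_t]+K',\qquad\text{where}\quad K'=\sum_t\Bigl(\E\binom{|O_t|}2-d_t\Bigr).
\end{equation}
The distribution of $|O_t|$ does not depend on the strategy. We set $K_1=K_0+w(K'+\sum_jr_j/2)$. This number is computable in polynomial time, and $K_1\le K_0+3M^3$.

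\emph{The starters go first.} Suppose $\Pi$ does not begin with the two starters. The first other job it picks is long with probability at least $1/(2k)$, by~\eqref{eq:prob}. In that case the later of the two starters is preceded by two long jobs, so it starts at time at least $h/2$. For both starters, $\nu-\E[X_j]\ge h/4$. By~\eqref{eq:identity},
\[
\nu\,\cost_q(\Pi)\ge K_0+\frac{h^2}{16k}\ge K_1+1 .
\]
From now on we consider only policies that begin with the starters. Machine $0$ is the machine of the shorter starter.

\emph{Loads and slots.} Run the game alongside the policy, with the same jobs and the same outcomes. A job of width $1$ may now be zero, and then it changes nothing. Let $f_a$ be the first free slot of machine $a$. We claim that the load of machine $a$ is always $h/2+hf_a+y_a$. This holds after the starters. As $f_0-f_1$ is odd and $|y_0|+|y_1|\le Y<h$, the machine of least load is the one that owns the first free slot. A long job increases its $f_a$ by $2k_j$ and its $y_a$ by $z_j$, so the claim is preserved.

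It follows that $|S_j-h(s_j+1/2)|\le Y$ for every job $j$ of the game. The starters start at time $0$. So the last sum in~\eqref{eq:identity} differs from $w\,\E[\sum_jr_j(s_j+1/2)]$ by at most $M^2Y/h$. It also follows that, at the end,
\[
\Gamma-h=h(|f_0-f_1|-1)\pm(y_0-y_1).
\]
Therefore $(\Gamma-h)^2\ge(y_0-y_1)^2$, with equality if $|f_0-f_1|=1$.

\emph{Changing the probabilities.} Let $H=(y_0-y_1)^2/4+w\sum_jr_js_j$. Since $s_j\le Mk$, we have $0\le H\le Y^2+M^3k$. By~\eqref{eq:prob}, the distributions of the outcomes in $I$ and in the game have total variation distance at most $2MY/h$. So the two expectations of $H$ differ by at most $4M^4Y^3k/h$. By~\eqref{eq:slots}, its expectation in the game is $\E[G]+wK'$. Substituting into~\eqref{eq:identity} gives
\begin{equation}\label{eq:compare}
\Bigl|\,\nu\,\cost_q(\Pi)-K_1-\E[G]-\Xi\,\Bigr|\le\frac{5M^4Y^3k}h\le\frac1{2k},
\end{equation}
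where $\Xi=\E[(\Gamma-h)^2-(y_0-y_1)^2]/4\ge0$ is an expectation over the outcomes in $I$. This proves~(b).

For (a), let $\Pi$ begin with the starters and then follow the given strategy. If a job of width $1$ is zero, which does not happen in the game, then $\Pi$ takes the remaining jobs in any order with the fillers last. By induction, $|f_0-f_1|\le2k-1$ at all times, so $|\Gamma-h|\le2kh$. A long filler reduces $|f_0-f_1|$ by $2$ if it exceeds $1$, and leaves it at $1$ otherwise. So we end with $|f_0-f_1|=1$ unless at least three of the $k+1$ fillers are zero. By~\eqref{eq:prob},
\[
\Xi\le M^3\Bigl(\frac{2Y}h\Bigr)^3k^2h^2=\frac{8M^3Y^3k^2}h\le\frac1{2k},
\]
and (a) follows from~\eqref{eq:compare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Given a word, compute the formula $\Psi$ of Fact~\ref{fact:ssat}, the game of Theorem~\ref{thm:game}, and the instances $I$ and $I^+$. Let
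\[
K=\frac1\nu\Bigl(K_1+\frac{F+4cn}k\Bigr)\qquad\text{and}\qquad\delta=\frac1{k\nu}.
\]
If $\val(\Psi)=1$, then Theorem~\ref{thm:game}(a), Lemma~\ref{lem:simulation}(a) and Lemma~\ref{lem:closing} give $\OPT_2(I^+)\le K$.

Conversely, let $\Pi$ be a non-idling policy for $I$ with $\cost_q(\Pi)<K+4\delta$. Since $k\ge F+9cn$, we have $\nu\,\cost_q(\Pi)<K_1+1$. By Lemma~\ref{lem:simulation}(b), $\Pi$ begins with the starters and then follows a strategy with
\begin{equation}\label{eq:decode}
k\,\E[G]<F+4cn+5\le F+9cn .
\end{equation}
Theorem~\ref{thm:game}(b) gives $\val(\Psi)>1/2$. So if $\val(\Psi)\le1/2$, there is no such policy, and $\OPT_2(I^+)\ge K+4\delta$ by Lemma~\ref{lem:closing}.

To pass to completion times, add $\sum_j\E[X_j]$ to the threshold. Membership in \PSPACE\ is Fact~\ref{fact:pspace}.
\end{proof}

\section{More Machines, Approximation, and Policies}\label{sec:more}

We first extend the hardness of the optimal value to every fixed number of machines.

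\begin{theorem}\label{thm:fixed}
Fix $m\ge2$ and $\gamma>0$, and consider Bernoulli jobs on $m$ machines. Deciding whether the minimum of $\E[\sum_jC_j]$ is at most a given threshold is \PSPACE-complete, and approximating this minimum within a factor $1+N^{-\gamma}$ is \PSPACE-hard. Both statements hold for polynomially bounded instances, under Turing reductions.
\end{theorem}

The proof adds one machine at a time, using a blocker job as in~\cite{MPUZ26}. Let $I$ be a Bernoulli instance with $N$ jobs, total size $T$, and smallest probability $q_{\min}$. Let $I'$ consist of $I$ and a \emph{blocker} with size $T+1$ and probability $\beta=1/\lceil NT/q_{\min}\rceil$. For a non-idling policy $\Pi$ for $I'$ on $m+1$ machines, let $\Pi'$ be the non-idling policy for $I$ on $m$ machines that takes the jobs in the order that $\Pi$ uses when the blocker is long.

\begin{lemma}\label{lem:blocker}
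We have $\OPT_{m+1}(I')=(1-\beta)\OPT_{m+1}(I)+\beta\,\OPT_m(I)$. Moreover, every $\Pi$ satisfies $\cost(\Pi')-\OPT_m(I)\le(\cost(\Pi)-\OPT_{m+1}(I'))/\beta$.
\end{lemma}

\begin{proof}
Starting the blocker first and continuing optimally shows that $\OPT_{m+1}(I')$ is at most the stated value. Both claims therefore follow once we prove
\begin{equation}\label{eq:blocker}
\cost(\Pi)\ge(1-\beta)\OPT_{m+1}(I)+\beta\,\cost(\Pi').
\end{equation}
Let $\mathcal E$ be the event that $\Pi$ picks a job of $I$ at a moment when it has started $m$ long jobs but not the blocker. This event is independent of the outcome of the blocker. If the job picked is long, the blocker starts at time at least $1$. So the expected start time of the blocker is at least $q_{\min}\Pr[\mathcal E]$.

Given that the blocker is zero, the jobs of $I$ cost at least $\OPT_{m+1}(I)$ in expectation. Suppose the blocker is long and $\mathcal E$ does not occur. Then the blocker starts at time $0$, and its machine is never used again. Each earlier job follows at most $m-1$ long jobs, and so starts at time $0$ under both $\Pi$ and $\Pi'$. Hence all jobs of $I$ have the same start times under the two policies. On $\mathcal E$, the start times under $\Pi'$ sum to at most $NT$. Altogether, $\cost(\Pi)$ exceeds the right-hand side of~\eqref{eq:blocker} by at least $(q_{\min}-\beta NT)\Pr[\mathcal E]\ge0$.
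\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
By Theorem~\ref{thm:two}, it is \PSPACE-hard to estimate $\OPT_2$ on polynomially bounded instances up to an inverse polynomial additive error $\delta$. By Lemma~\ref{lem:blocker}, estimates of $\OPT_{m+1}(I')$ and $\OPT_{m+1}(I)$ with error $\beta\delta/2$ give an estimate of $\OPT_m(I)$ with error $\delta$. If $I$ is polynomially bounded, then so are $I'$ and $1/\beta$. By induction, the same hardness holds for every fixed $m\ge2$. An oracle for the decision problem yields such estimates by binary search. With Fact~\ref{fact:pspace}, this proves the first statement.

It remains to turn an additive error $\delta\le1$ into a factor. The total completion time of a non-idling policy for $I$ is at most $NT$. Add $D$ jobs of size $1$ and probability $\epsilon$, and let $N'=N+D$. Choose $D$ and $1/\epsilon$ to be polynomially bounded integers with
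\[
(N')^{-\gamma}(NT+1)\le\delta/2\qquad\text{and}\qquad D\epsilon\cdot N'(T+D)\le\delta/4 .
\]
Under any non-idling policy, the event that some new job is long contributes at most $\delta/4$ to the expected total completion time. Starting the new jobs first therefore shows that the minimum increases by at most $\delta/4$. Conversely, a policy for the enlarged instance gives a policy for $I$, by treating the new jobs as zero, and this policy is more expensive by at most $\delta/4$. So a factor $1+(N')^{-\gamma}$ on the enlarged instance gives an additive error of at most $\delta$ on $I$, both for values and for policies.
\end{proof}

Finally we turn to the policy itself. We say that an algorithm or a circuit \emph{implements} a policy if it returns the next job that the policy starts, given the instance and the sequence of jobs started so far with their outcomes. It need not report start times or any information about the cost.

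\begin{theorem}\label{thm:policy}
Fix $m\ge2$ and $\gamma>0$. Call a policy for Bernoulli jobs on $m$ machines \emph{near-optimal} if its expected total completion time is at most $1+N^{-\gamma}$ times the minimum.
\begin{enumerate}
\item[(a)] If a polynomial time algorithm implements a near-optimal policy on every instance, then $\textup{P}=\PSPACE$.
\item[(b)] If every instance has a near-optimal policy that is implemented by a circuit of polynomial size, then $\PSPACE=\textup{MA}$.
\end{enumerate}
It suffices that the respective assumption holds for polynomially bounded instances.
\end{theorem}

\begin{proof}
By Fact~\ref{fact:nonidle} we may assume that the policies are non-idling. Apply the last paragraph of the proof of Theorem~\ref{thm:fixed}, and then Lemma~\ref{lem:blocker} $m-2$ times. Each of these transformations computes a decision of the new policy from polynomially many decisions of the old one. So on each instance $I^+$ from Section~\ref{sec:two} we obtain an algorithm, respectively a circuit, of polynomial complexity that implements a two-machine policy $\Pi$ with $\cost(\Pi)\le\OPT_2(I^+)+\delta$.

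(a) Take a language in \PSPACE\ and a word. Apply Fact~\ref{fact:ssat} to the language and to its complement, which gives formulas $\Psi_+$ and $\Psi_-$ on disjoint variables. Form $\Psi$ by putting a new existential variable $x_1$ in front of the variables of both. Add the literal $\neg x_1$ to every clause of $\Psi_+$, and the literal $x_1$ to every clause of $\Psi_-$. Then $\val(\Psi)=1$. Exactly one choice of $x_1$ leaves a value greater than $1/2$, and this choice is $+1$ if and only if the word is in the language.

Build $I$ and $I^+$ from $\Psi$. Then $\OPT_2(I^+)\le K$. By Lemma~\ref{lem:closing} and $q\ge1/2$, we have $\cost_q(\Pi^{\mathrm{long}})\le K+2\delta$. By~\eqref{eq:decode} and Theorem~\ref{thm:game}(b), the third job of $\Pi^{\mathrm{long}}$ reveals the correct choice of $x_1$. We find this job by asking for at most five decisions of $\Pi$, reporting every job as long. This decides the language in polynomial time.

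(b) Take a language in \PSPACE\ and the instance $I^+$ of Theorem~\ref{thm:two}. The prover sends a circuit. The verifier reads it as a non-idling policy, replacing any invalid output by the first unstarted job. The sum of start times is polynomially bounded. So polynomially many simulations estimate the cost of this policy within $\delta$, with probability at least $2/3$. The verifier accepts if the estimate is at most $K+2\delta$. For words in the language, some circuit has cost at most $K+\delta$. For all other words, every circuit has cost at least $K+4\delta$. Hence $\PSPACE\subseteq\textup{MA}$, and the reverse inclusion always holds.
\end{proof}

\section*{Conclusions}

Minimizing the expected total completion time is solved by SEPT on one machine, and it is \PSPACE-complete on any larger fixed number of machines. The hardness concerns the decisions of a policy as much as its cost. It persists for Bernoulli jobs, for polynomially bounded numbers, and for inverse polynomial relative error. For $m\ge3$ we have proved it only under Turing reductions.

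Our results do not rule out an approximation within $1+\eta$ for constant $\eta>0$. For Bernoulli jobs, the remaining question is whether the quasi-polynomial scheme of~\cite{Hwang26} can be improved to a PTAS. For general distributions, we do not know whether some constant factor is hard to achieve.

\appendix

\section{Deferred Proofs}\label{app:proofs}

\subsection{Proof of Fact~\ref{fact:nonidle}}

\begin{proof}
The outcomes of the jobs started so far determine everything that $\Pi$ observes until its next start. So they determine the next job, and a non-idling policy can follow the same order. Fix a realization, and assume by induction that the jobs before $j$ start no later than under $\Pi$. Under $\Pi$, at most $m-1$ of them complete after time $S_j$, because $j$ needs a free machine. The same then holds in the non-idling schedule. So some machine there has load at most $S_j$ when $j$ is picked.
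\end{proof}

\subsection{Proof of Fact~\ref{fact:pspace}}

\begin{proof}
Scale the instance so that all possible processing times are integers, and let $T$ be the sum over the jobs of their largest possible processing times. Given a policy, round every start time down to an integer, keeping the machines and the order of the starts. Since $X_j$ is an integer, $S_j+X_j\le\tau$ implies $\lfloor S_j\rfloor+X_j\le\lfloor\tau\rfloor$. So the rounded schedule is feasible, and every completion that the original policy has seen by time $\tau$ has occurred in the rounded schedule by time $\lfloor\tau\rfloor$. The rounded policy is therefore non-anticipatory, and it costs no more. Periods in which all machines are idle reveal nothing and can be cut out. Hence we may assume that all start times are integers in $[0,T]$.

A state consists of the current time, the unstarted jobs, and the running jobs with their start times. It has polynomial size. An action is to start a given job at a given integer time unless some job completes first, or to wait for the next completion. Each transition starts or completes a job, so the Bellman recursion has depth at most $2N$. We evaluate it depth first, enumerating the actions and outcomes at each level. If the value of each state is multiplied by the probability of the observations leading to it, all values have the product of the input denominators as a common denominator. So polynomial space suffices.
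\end{proof}

\end{document}
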